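\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks,citecolor=red]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Riesz transforms and the angle of ellipticity]{Riesz transforms associated with elliptic operators and the angle of ellipticity.\\[0.3cm]
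{\small Sharp growth in the dimension and sharp weighted estimates for boundary value problems.}}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $L$ be a divergence form elliptic operator on $\R^n$ whose bounded measurable coefficients have numerical range in a sector of half-angle $\omega$. We prove that, for given ellipticity constants, the largest possible $L^2$ norm of the Riesz transform $\nabla L^{-1/2}$ is $n^{\omega/\pi}$, up to a logarithmic factor. Real coefficients already produce this growth, and the Kato square root property fails on Wiener space. The upper bound comes from a short proof of the Kato estimate that needs no $T(b)$ argument. We also treat $t$-independent elliptic systems in the upper half-space, with no symmetry or block structure. We prove that the Dirichlet and Neumann problems with data in $\dot H^s$ and $\dot H^{s-1}$ are compatibly well posed for $\omega/\pi<s<1-\omega/\pi$. No larger open interval works for all coefficients of angle $\omega$.
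\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hardy spaces adapted to an elliptic operator $L=-\Div(A\nabla)$ with complex bounded coefficients were developed by S. Hofmann, S. Mayboroda, and A. McIntosh in \cite{HM,HMM}, after the $L^p$ theory of P. Auscher \cite{A}. Muckenhoupt weights were brought in by P. Auscher and J.M. Martell \cite{AM} and, for Hardy spaces, by J.M. Martell and C. Prisuelos-Arribas \cite{MP1,MP2,P}. The last of these papers identifies the weighted Hardy space of the conical square function with that of the Riesz transform $\nabla L^{-1/2}$. What this theory says about the Riesz transform is derived from the unweighted case $p=2$, namely the Kato estimate
\begin{equation}\label{kato}
K^{-1}\|\nabla f\|_{L^2(\R^n)}\le \|L^{1/2}f\|_{L^2(\R^n)}\le K\|\nabla f\|_{L^2(\R^n)}.
\end{equation}
It was proved by P. Auscher, S. Hofmann, M. Lacey, A. McIntosh, and P. Tchamitchian in \cite{AHLMT}; see \cite{AHMT} for systems.

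When $A$ is Hermitian, more is true in two respects. First, $K$ does not depend on $n$, which is the starting point for dimension-free estimates such as those of E.M. Stein \cite{St} and P.-A. Meyer \cite{Me}. The proof in \cite{AHLMT}, in contrast, uses doubling and covers the unit sphere of $\CC^n$ by small caps, so the constant it gives is at least exponential in $n$. Second, $L^{1/2}$ is the Dirichlet-to-Neumann map of the block equation $\partial_t^2u=Lu$, and for Hermitian coefficients \eqref{kato} extends to all $t$-independent equations. Without symmetry this extension is false. In this paper we determine how much is lost in each of the two respects. Both losses are measured by the same number.

We normalize the upper ellipticity constant to be $1$. Given $\kappa\ge1$ and $0\le\omega<\pi/2$, we write $A\in\Ecal(\kappa,\omega)$ if $A$ is a measurable field of complex square matrices on $\R^n$ such that, for almost every $x$ and all $\xi\neq0$,
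\begin{equation}\label{ell}
\Re\langle A(x)\xi,\xi\rangle\ge\kappa^{-1}|\xi|^2,\qquad |A(x)\xi|\le|\xi|,\qquad |\arg\langle A(x)\xi,\xi\rangle|\le\omega .
\end{equation}
The first two conditions imply the third with $\omega=\arccos(1/\kappa)$. So the third is no restriction, and we always assume that $\kappa\cos\omega\ge1$. We set
$$
\gamma:=\frac{\omega}{\pi}\in\Big[0,\frac12\Big).
$$
We allow $L$ to be a system of $m$ equations, in which case $A$ has size $N:=nm$. For a single equation, $N$ is the dimension $n$. Our first theorem is proved in Section \ref{sec:riesz}.

\begin{theorem}\label{thm:dim}
There are absolute constants $C,c>0$ such that the following hold for all $n,m\ge1$ and all $\kappa,\omega$ as above.
\begin{enumerate}
\item[$(a)$] For every $A\in\Ecal(\kappa,\omega)$, the domain of $L^{1/2}$ is $W^{1,2}(\R^n;\CC^m)$ and \eqref{kato} holds with
$$K=C\kappa^{10}N^{\gamma}\big(\log(eN)\big)^{10\gamma}.$$
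\item[$(b)$] There is $A\in\Ecal(\kappa,\omega)$ with real entries such that
$$\|\nabla L^{-1/2}\|_{L^2\to L^2}\ge c(\cos\omega)^{3/2}N^{\gamma}.$$
\end{enumerate}
\end{theorem}

Thus the best constant in the Kato estimate, for equations with ellipticity constants $\lambda\le\Lambda$, is
$$
n^{\frac1\pi\arccos(\lambda/\Lambda)+o(1)}\qquad\text{as } n\to\infty .
$$
Also, if $\kappa$ stays bounded, \eqref{kato} holds uniformly on a family of classes $\Ecal(\kappa,\omega)$ if and only if $\omega\log N$ stays bounded.

The lower bound has a counterpart in infinite dimensions. Let $\mu$ be the standard Gaussian product measure on $\R^{\mathbb N}$, and let $\nabla:\mathbb D^{1,2}\subset L^2(\mu)\to L^2(\mu;\ell^2)$ be the Malliavin gradient. J. Maas and J. van Neerven \cite{MvN} studied constant coefficients in this setting. For this gradient the square root property then always holds, although it may fail when $\nabla$ is composed with an unbounded operator. Variable coefficients behave differently.

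\begin{theorem}\label{thm:wiener}
For every $0<\omega<\pi/2$ there is a measurable field $A$ on $\R^{\mathbb N}$ of real operators on $\ell^2$, satisfying \eqref{ell} with $\kappa=1/\cos\omega$ and $|A-I|\le\omega$, such that the domain of $(\nabla^*A\nabla)^{1/2}$ is not contained in $\mathbb D^{1,2}$.
\end{theorem}

In Section \ref{sec:bvp} we turn to systems
\begin{equation}\label{bvp}
\Div_{t,x}\big(A(x)\nabla_{t,x}u\big)=\Div_{t,x}G\qquad\text{in }\R^{n+1}_+=\{(t,x):t>0,\ x\in\R^n\},
\end{equation}
where $A$ now has size $m(n+1)$. Problems with $L^2$ data are well posed for Hermitian, block, and constant coefficients and for their small perturbations; see \cite{AAM} and the references there. For real non-symmetric equations the Dirichlet problem is solvable in some $L^p$ \cite{HKMP}, but the $L^2$ estimates can fail \cite{KKPT,KR}. Data of fractional smoothness $s$ were studied by A. Barton and S. Mayboroda \cite{BM} and by A. Amenta and P. Auscher \cite{AA}. For general coefficients, to our knowledge, well-posedness was available only for $s$ in a small unspecified neighbourhood of the energy exponent $1/2$. We find the optimal interval. The precise meaning of the problems is given in Section \ref{sub:half}.

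\begin{theorem}\label{thm:bvp}
Let $n,m\ge1$, and fix either the Dirichlet or the Neumann condition.
\begin{enumerate}
\item[$(a)$] Let $A\in\Ecal(\kappa,\omega)$ and $|a|<1-2\gamma$. For every $G\in L^2(t^a)$, problem \eqref{bvp} has a unique solution in $L^2(t^a)$. It is the energy solution if also $G\in L^2$, and
\begin{equation}\label{weighted}
\iint_{\R^{n+1}_+}|\nabla u|^2\,t^a\,dx\,dt\le C_{\kappa,\omega,a}\iint_{\R^{n+1}_+}|G|^2\,t^a\,dx\,dt .
\end{equation}
Consequently, the Dirichlet problem with data in $\dot H^s$ and the Neumann problem with data in $\dot H^{s-1}$ are compatibly well posed for $\gamma<s<1-\gamma$.
\item[$(b)$] Let $1-2\gamma<|a|<1$. There are $\kappa$ and $A\in\Ecal(\kappa,\omega)$, with real entries, whose energy solutions do not satisfy \eqref{weighted} with any constant.
\end{enumerate}
\end{theorem}

Flattening a Lipschitz graph replaces $A$ by a congruent matrix, which has the same angle. Hence part $(a)$ holds above any Lipschitz graph, with powers of the distance to the boundary as weights, and the range does not depend on the Lipschitz constant. We do not decide whether the logarithm in Theorem \ref{thm:dim} is needed, and we do not treat the endpoints $|a|=1-2\gamma$.

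The main step towards Theorem \ref{thm:dim} is taken in Section \ref{sec:square}, where we prove \eqref{kato} from scratch with $K\le C_\kappa(N\log 2n)^{1/2}$. On each cube of a grid we replace $\nabla f$ by the $L$-harmonic gradient of least norm that has the same mean. The differences between generations are square summable, because certain matrices attached to the cubes increase on average under subdivision. For $n=m=1$ this is the adapted martingale of R. Coifman, P. Jones, and S. Semmes \cite{CJS}. The matrices are a variant of the subadditive quantities of stochastic homogenization; see S. Armstrong, T. Kuusi, and J.-C. Mourrat \cite{AKM}. The faces of the cubes are handled by averaging over grids, an idea of F. Nazarov, S. Treil, and A. Volberg \cite{NTV}.

The exponent $\gamma$ arises in Section \ref{sec:interp}, by interpolation between Hermitian coefficients and coefficients of angle close to $\pi/2$. Interpolation in the coefficients, along a different family, was used by T. B\"ohnlein and M. Egert \cite{BE} to estimate the exponents $p_+(L)$ and $q_+(L)$. The example in Theorem \ref{thm:dim} realizes by a differential operator the mechanism of A. McIntosh's abstract counterexample \cite{Mc}, which couples lacunary frequencies with a Toeplitz matrix. For related growth phenomena see \cite{Mei} on matrix paraproducts and \cite{G} on block triangular factorizations. The Hermitian case of Theorem \ref{thm:bvp} uses a comparison argument in the manner of G. Savar\'e \cite{Sa}, and the examples for part $(b)$ place the coefficients of \cite{KKPT} in a re-entrant corner.

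\section{Preliminaries}

The letters $C,c$ stand for absolute positive constants. In particular they never depend on $n$ or $m$; any dependence is shown by subscripts. We write $|\cdot|$ for the Euclidean norm of a vector and the operator norm of a matrix, and $|\cdot|_{HS}$ for the Hilbert--Schmidt norm. The $L^2$ norm is $\|\cdot\|$, and the $L^2(Q)$ norm is $\|\cdot\|_Q$. Gradients of $\CC^m$-valued functions on $\R^n$ take values in $\CC^m\otimes\CC^n=\CC^N$.

\subsection{Elliptic operators}
The operator $L$ is the maximal accretive operator on $L^2(\R^n;\CC^m)$ given by the form $\int\langle A\nabla f,\nabla g\rangle$ on $W^{1,2}$. Its adjoint is given by $A^*$, and $\Ecal(\kappa,\omega)$ is stable under adjoints. The domain $D(L)$ is a core for $L^{1/2}$, and $(L^{1/2})^*=(L^*)^{1/2}$; we refer to \cite{H} for the functional calculus. A function $h\in W^{1,2}(Q;\CC^m)$ is \emph{$L$-harmonic} in the cube $Q$ if $\int_Q\langle A\nabla h,\nabla\varphi\rangle=0$ for all $\varphi\in W^{1,2}_0(Q;\CC^m)$.

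\subsection{Operators}
For a maximal accretive operator $T$ on a Hilbert space, let
$$
\Qcal_t:=tT(I+t^2T)^{-1}=t^{-1}\big(I-(I+t^2T)^{-1}\big),\qquad
\Gcal_T(f):=\Big(\int_0^\infty\|\Qcal_tf\|^2\frac{dt}t\Big)^{1/2}.
$$
Except in Lemma \ref{lem:abstract}, we take $T=L$. For $G\in L^2(\R^n;\CC^N)$, let $v=\Theta_tG\in W^{1,2}$ be the solution of
$$
\int\langle v,\varphi\rangle+t^2\int\langle A\nabla v,\nabla\varphi\rangle=t\int\langle G,\nabla\varphi\rangle,\qquad\varphi\in W^{1,2}.
$$
Then $\Qcal_tf=\Theta_t(A\nabla f)$ for $f\in W^{1,2}$. From the contractivity of the resolvent and the choice $\varphi=v$ we get
\begin{equation}\label{basic}
\|\Qcal_tf\|\le 2t^{-1}\|f\|,\qquad\|\Theta_tG\|\le\kappa^{1/2}\|G\|,\qquad\|\Theta_tG\|\le t\|\Div G\|.
\end{equation}

\subsection{Grids}
Given an integer $b\ge2$ and $y\in\R^n$, the grid with base $b$ and origin $y$ has generations
$$\Dcal_k:=\{y+b^{-k}(l+[0,1)^n):l\in\Z^n\},\qquad k\in\Z.$$
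We write $F_Q$ for the mean of $F$ on $Q$, and $E_kF:=\sum_{Q\in\Dcal_k}F_Q\one_Q$. By orthogonality, $\sum_k\|E_{k+1}F-E_kF\|^2\le\|F\|^2$. We also use the martingale Carleson embedding theorem, which follows from Doob's inequality. It says that if the numbers $\alpha_Q\ge0$ satisfy $\sum_{Q'\subset Q}\alpha_{Q'}\le M|Q|$ for every cube $Q$ of the grid, then
\begin{equation}\label{carleson}
\sum_Q\alpha_Q|F_Q|^2\le4M\|F\|^2 .
\end{equation}

\subsection{Weighted spaces on the half-space}\label{sub:half}
Here $\nabla=\nabla_{t,x}$. Let $\mathscr D$ be $C_c^\infty(\R^{n+1}_+;\CC^m)$ for the Dirichlet condition and $C_c^\infty(\overline{\R^{n+1}_+};\CC^m)$ for the Neumann condition. For $|a|<1$, let $L^2(t^a):=L^2(\R^{n+1}_+,t^a\,dx\,dt)$, and let $V_a$ be the closure of $\nabla\mathscr D$ in $L^2(t^a)$. A \emph{solution of \eqref{bvp} in $L^2(t^a)$} is a field $\nabla u\in V_a$ such that
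\begin{equation}\label{weak}
\iint\langle A\nabla u,\nabla\varphi\rangle=\iint\langle G,\nabla\varphi\rangle,\qquad\varphi\in\mathscr D .
\end{equation}
For $a=0$ the Lax--Milgram lemma gives a unique solution $\nabla u=:\Rcal_AG$, the \emph{energy solution}. If $P$ is the orthogonal projection onto $V_0$, then $\Rcal_A=(PA|_{V_0})^{-1}P$. Hence this second order Riesz transform depends holomorphically on $A$, satisfies $\Rcal_A^*=\Rcal_{A^*}$, and has norm at most $1/\lambda$ when $\Re A\ge\lambda$.

Boundary data are included as follows. Let $0<s<1$ and $a=1-2s$. By Plancherel's theorem, the Poisson extension $v=e^{-t\sqrt{-\Delta}}f$ satisfies $\|\nabla v\|_{L^2(t^a)}=c_s\|f\|_{\dot H^s}$. The Dirichlet problem with datum $f\in\dot H^s$ asks for $\Div A\nabla u=0$ and $\nabla(u-v)\in V_a$. This is \eqref{weak} for $u-v$, with $G=-A\nabla v$. The Neumann problem with datum $g\in\dot H^{s-1}$ asks for $\nabla u\in V_a$ with $\iint\langle A\nabla u,\nabla\varphi\rangle=\langle g,\varphi(0,\cdot)\rangle$ for $\varphi\in\mathscr D$. This is \eqref{weak} with $G=\nabla v$ and $f=(-\Delta)^{-1/2}g$. We call these problems \emph{compatibly well posed} if they have unique solutions, bounded in terms of the data, that agree with the energy solutions whenever both are defined. The last requirement is not automatic; see \cite{Ax}.

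\section{Auxiliary results}

We collect four lemmas. The first two are standard, and we prove them to show that their constants are absolute.

\begin{lemma}\label{lem:abstract}
Let $T$ be maximal accretive and $\Psi(z):=z(1+z)^{-2}$. If $\Gcal_T(f)<\infty$, then $f\in D(T^{1/2})$ and
\begin{equation}\label{calderon}
T^{1/2}f=\lim_{j\to\infty}\frac{16}\pi\int_{1/j}^j\Psi(t^2T)\Qcal_tf\,\frac{dt}t .
\end{equation}
The truncated integrals, and hence $T^{1/2}f$, have norm at most $C\Gcal_T(f)$.
\end{lemma}

\begin{proof}
For $\Re z\ge0$ we have $|\Psi(z)|\le|z|/(1+|z|^2)$. By von Neumann's inequality, every finite sum $\sum_k\pm\Psi(4^kt^2T^*)$ has norm at most $C$. Averaging over the signs and integrating over $1<t<2$ gives $\int_0^\infty\|\Psi(t^2T^*)g\|^2\frac{dt}t\le C\|g\|^2$. By duality, for every compact interval $J\subset(0,\infty)$,
$$
\Big\|\int_J\Psi(t^2T)\Qcal_tf\,\frac{dt}t\Big\|\le C\Big(\int_J\|\Qcal_tf\|^2\frac{dt}t\Big)^{1/2}.
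$$
This gives the bound and shows that the limit in \eqref{calderon} exists; call it $h$. On $D(T)$, \eqref{calderon} is the usual formula of the functional calculus, since $\int_0^\infty s^2(1+s^2)^{-3}ds=\pi/16$. Therefore $T^{1/2}(I+\varepsilon T)^{-1}f=(I+\varepsilon T)^{-1}h$. We let $\varepsilon\to0$ and use that $T^{1/2}$ is closed.
\end{proof}

For a cube $Q$ and $G\in L^2(Q;\CC^N)$, let $\Ncal_QG$ be the function in $W^{1,2}(Q;\CC^m)$ with mean zero whose gradient is the orthogonal projection of $G$ onto $\nabla W^{1,2}(Q;\CC^m)$. In particular $\|\nabla\Ncal_QG\|_Q\le\|G\|_Q$.

\begin{lemma}\label{lem:neumann}
Let $Q\in\Dcal_k$ and $i\ge k$. If $E_iG=0$ on $Q$, then $\|\Ncal_QG\|_Q\le b^{-i}\|G\|_Q$.
\end{lemma}

\begin{proof}
Put $\phi=\Ncal_QG$ and solve $-\Delta\zeta=\phi$ in $Q$ with Neumann conditions. Expansion in cosine series shows that $\zeta\in W^{2,2}$ and $\sum_{j,l}\|\partial_j\partial_l\zeta\|_Q^2=\|\phi\|_Q^2$. The Poincar\'e constant of a cube of side $\ell$ is $\ell/\pi$ in every dimension. Hence
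$$
\|\phi\|_Q^2=\int_Q\langle\nabla\phi,\nabla\zeta\rangle=\int_Q\langle G,\nabla\zeta-E_i\nabla\zeta\rangle\le\frac{b^{-i}}\pi\|G\|_Q\|\phi\|_Q .\qedhere
$$
\end{proof}

Let $Q^\circ$ be the cube concentric with $Q$ whose side is $(1-\frac1{2n})\ell(Q)$. By Bernoulli's inequality, $|Q^\circ|\ge|Q|/2$. The next estimate is of Caccioppoli type.

\begin{lemma}\label{lem:cacc}
Let $A\in\Ecal(\kappa,\omega)$, $f\in W^{1,2}(\R^n;\CC^m)$, and $\ell(Q)\ge16n\kappa^{1/2}t$. Suppose that $f=h+\phi+\psi$ on $Q$, where the three functions are in $W^{1,2}(Q;\CC^m)$ and $h$ is $L$-harmonic in $Q$. Then
$$
\|\Qcal_tf\|_{Q^\circ}^2\le\frac18\|\Qcal_tf\|_Q^2+C\kappa\big(t^{-1}\|\phi\|_Q+\|\nabla\psi\|_Q\big)^2 .
$$
\end{lemma}

\begin{proof}
Put $v=\Qcal_tf$, $z=v-\phi/t$, $d_0=t^{-1}\|\phi\|_Q$, and $d_1=\|\nabla\psi\|_Q$. Since $v=\Theta_t(A\nabla f)$, for $\varphi\in W_0^{1,2}(Q;\CC^m)$ we have
$$
\int_Q\langle z,\varphi\rangle+t^2\int_Q\langle A\nabla z,\nabla\varphi\rangle=t\int_Q\langle A\nabla\psi,\nabla\varphi\rangle-t^{-1}\int_Q\langle\phi,\varphi\rangle .
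$$
Let $\eta=\min\{1,4n\dist(\cdot,\partial Q)/\ell(Q)\}$. Then $\eta=1$ on $Q^\circ$ and $t|\nabla\eta|\le\varepsilon:=\frac14\kappa^{-1/2}$. Take $\varphi=\eta^2z$, and write $X=\|\eta z\|_Q$ and $Y=t\|\eta\nabla z\|_Q$. Taking real parts,
$$
X^2+\kappa^{-1}Y^2\le(d_0+2\varepsilon d_1)X+(2\varepsilon\|z\|_Q+d_1)Y .
$$
By Young's inequality, $X^2\le(d_0+2\varepsilon d_1)X+\frac\kappa4(2\varepsilon\|z\|_Q+d_1)^2$. Thus $X\le d_0+\kappa^{1/2}d_1+\frac14\|z\|_Q$. Since $\|z-v\|_Q=d_0$, we obtain
$$\|v\|_{Q^\circ}\le\tfrac14\|v\|_Q+\tfrac94d_0+\kappa^{1/2}d_1,$$
and it remains to square.
\end{proof}

The last lemma is the algebraic part of the lower bound. Coordinates are numbered from $0$ to $N-1$.

\begin{lemma}\label{lem:matrix}
Let $0<\omega<\pi/2$, $\kappa=1/\cos\omega$, and
$$
M_{jl}:=\frac{\sin\omega}{\pi(\gamma+j-l)},\qquad0\le j,l<N .
$$
Then $M$ satisfies \eqref{ell} and $|M-I|\le\omega$. Moreover, there are $p^0,\dots,p^{N-1}\in\R^N$ such that $p^k_j=0$ for $j>k$, $(Mp^k)_j=0$ for $j<k$, and
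$$
|p^k|\le\kappa,\qquad\Big|\sum_{k=0}^{N-1}p^k\Big|\ge\frac23N^{\frac12+\gamma}.
$$
\end{lemma}

\begin{proof}
With $\widehat\xi(\theta)=\sum_l\xi_le^{-il\theta}$, direct integration gives
$$
\langle M\xi,\zeta\rangle=\frac1{2\pi}\int_0^{2\pi}e^{i\gamma(\theta-\pi)}\,\widehat\xi(\theta)\,\overline{\widehat\zeta(\theta)}\,d\theta .
$$
The symbol has modulus $1$ and argument in $[-\omega,\omega]$, which proves the assertions about $M$. Next fix $k$ and expand in partial fractions:
$$
\frac{\prod_{j=0}^{k-1}(x-j)}{\prod_{l=0}^{k}(x+\gamma-l)}=\sum_{l=0}^k\frac{c_l}{x+\gamma-l}.
$$
The behaviour at infinity gives $\sum_lc_l=1$, and the residue at $k-\gamma$ is $c_k=\prod_{i=1}^k(1-\gamma/i)$. Let $p^k=c_k^{-1}(c_0,\dots,c_k,0,\dots,0)$. Evaluating at $x=j<k$ shows that $(Mp^k)_j=0$. Since $p^k_k=1$,
$$\kappa^{-1}|p^k|^2\le\langle Mp^k,p^k\rangle=(Mp^k)_k\le|p^k|.$$
Finally, $(1-\gamma/i)^{-1}\ge1+\gamma/i\ge(1+1/i)^\gamma$, so the coordinates of $p^k$ add up to $1/c_k\ge(k+1)^\gamma$. Those of $\sum_kp^k$ then add up to at least $N^{1+\gamma}/(1+\gamma)$, and we conclude by the Cauchy--Schwarz inequality.
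\end{proof}

\section{Interpolation results}\label{sec:interp}

Suppose that an estimate for Hermitian coefficients extends to all coefficients at the cost of a large factor $R$. We show that at angle $\omega$ the cost is essentially $R^{2\gamma}$.

\begin{theorem}\label{thm:interp}
Let $\Phi$ be a complex function on the set of bounded, uniformly elliptic matrix fields of a given size on $\R^n$. Assume that $z\mapsto\Phi(A_z)$ is holomorphic for every $L^\infty$-holomorphic family $A_z$ in this set. Let $R\ge1$ and $\sigma\ge0$. Assume that, whenever $\Re A\ge\lambda$ and $|A|\le\Lambda$ with $0<\lambda\le1\le\Lambda$,
$$
|\Phi(A)|\le R(\Lambda/\lambda)^\sigma,\qquad\text{and}\qquad|\Phi(A)|\le(\Lambda/\lambda)^\sigma\quad\text{if }A=A^* .
$$
Then, for every $A\in\Ecal(\kappa,\omega)$,
$$
|\Phi(A)|\le C_\sigma\kappa^{2\sigma}R^{2\gamma}\big(\log(eR)\big)^{2\gamma\sigma}.
$$
\end{theorem}

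\begin{proof}
If $\omega=0$, then $A$ is Hermitian and there is nothing to prove. Put $\delta=1/\log(eR)\in(0,1]$ and $\omega_0=\pi/2-\delta$. If $\omega\ge\omega_0$, then $R^{1-2\gamma}\le R^\delta\le e$ and the first hypothesis suffices. So let $0<\omega<\omega_0$.

We use the sectoral decomposition of a matrix (cf. \cite{DJ}). Define pointwise
$$
S=\frac{A+A^*}2,\qquad H=S^{-1/2}\frac{A-A^*}{2i}S^{-1/2},\qquad W=(I+H^2)^{1/4}S^{1/2},
$$
and $\Xi=\arctan H$. By \eqref{ell}, $|H|\le\tan\omega$. Thus $\Xi$ is Hermitian with $|\Xi|\le\omega$, and $\kappa^{-1}\le W^*W\le1/\cos\omega\le\kappa$. Moreover $A=S^{1/2}(I+iH)S^{1/2}=W^*e^{i\Xi}W$. Consider the entire family
$$
A_z:=W^*e^{iz\Xi/\omega}W .
$$
We have $A_\omega=A$, and $A_z$ is Hermitian when $\Re z=0$. The matrix $e^{iz\Xi/\omega}$ is normal, with eigenvalues $e^{i\tau z}$ where $-1\le\tau\le1$. Hence, for $|\Re z|<\pi/2$,
$$
|A_z|\le\kappa e^{|\Im z|},\qquad\Re A_z\ge\kappa^{-1}e^{-|\Im z|}\cos(\Re z).
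$$
It follows that $e^{z^2}\Phi(A_z)$ is holomorphic near the strip $0\le\Re z\le\omega_0$ and bounded on it. Its modulus is at most $C_\sigma\kappa^{2\sigma}$ on the left edge and at most $C_\sigma\kappa^{2\sigma}R\delta^{-\sigma}$ on the right edge. By the three lines theorem,
$$
|\Phi(A)|\le C_\sigma\kappa^{2\sigma}(R\delta^{-\sigma})^{\omega/\omega_0}.
$$
To finish, observe that $\frac\omega{\omega_0}-2\gamma=\frac\omega{\omega_0}\cdot\frac{2\delta}\pi\le\delta$ and that $(R\delta^{-\sigma})^\delta\le C_\sigma$.
\end{proof}

\section{Boundedness of the vertical square function}\label{sec:square}

In this section the angle plays no role, and \eqref{kato} is not assumed.

\begin{theorem}\label{thm:square}
For every $A\in\Ecal(\kappa,\omega)$ and $f\in W^{1,2}(\R^n;\CC^m)$,
$$
\Gcal_L(f)\le C\kappa^4\big(N\log(2n)\big)^{1/2}\|\nabla f\| .
$$
\end{theorem}

We deduce it from the following approximation by piecewise $L$-harmonic gradients.

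\begin{proposition}\label{prop:martingale}
Let $A\in\Ecal(\kappa,\omega)$ and fix a grid. There are linear operators $S_k$, $k\in\Z$, on $L^2(\R^n;\CC^N)$ such that, for every $F$:
\begin{enumerate}
\item[$(a)$] on each $Q\in\Dcal_k$, $S_kF$ is the gradient of a function that is $L$-harmonic in $Q$;
\item[$(b)$] $E_kS_kF=E_kF$;
\item[$(c)$] $\sum_{k\in\Z}\|S_{k+1}F-S_kF\|^2\le27\kappa^6N\|F\|^2$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition \ref{prop:martingale}}
Let $\mathcal H_k$ be the space of fields in $L^2(\R^n;\CC^N)$ whose restriction to each $Q\in\Dcal_k$ is the gradient of an $L$-harmonic function in $Q$. No matching is required across the faces. This space is closed, by Poincar\'e's inequality, and $\mathcal H_k\subset\mathcal H_{k+1}$. Let $\Pi_k$ be the orthogonal projection onto $\mathcal H_k$. It acts on each cube of $\Dcal_k$ separately. For $Q\in\Dcal_k$ define an $N\times N$ matrix $B_Q$ by
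$$
B_Qq:=\big(\Pi_k(q\one_Q)\big)_Q,\qquad q\in\CC^N,
$$
and set $B_k=\sum_{Q\in\Dcal_k}B_Q\one_Q$. If $Z\in L^2$ is constant on the cubes of $\Dcal_k$, then
\begin{equation}\label{Bk}
E_k\Pi_kZ=B_kZ,\qquad\|\Pi_kZ\|^2=\int\langle B_kZ,Z\rangle .
\end{equation}

We first show that $B_Q$ is Hermitian with
\begin{equation}\label{Bbounds}
\kappa^{-2}\le B_Q\le1 .
\end{equation}
In view of \eqref{Bk}, only the lower bound needs proof. Given $q\ne0$, let $h$ be the $L$-harmonic function in $Q$ that has the boundary values of the linear function with gradient $q$. Then $(\nabla h)_Q=q$, and $\kappa^{-1}\|\nabla h\|_Q^2\le\Re\int_Q\langle A\nabla h,q\rangle$. So $\|\nabla h\|_Q\le\kappa\|q\|_Q$. Since $\one_Q\nabla h\in\mathcal H_k$,
$$
\|q\|_Q^2=\int_Q\langle q,\nabla h\rangle=\int_Q\langle\Pi_k(q\one_Q),\nabla h\rangle\le\kappa\|\Pi_k(q\one_Q)\|\,\|q\|_Q,
$$
and \eqref{Bbounds} follows.

Next we prove a Carleson estimate for the increments of $B_k$. Because $\mathcal H_k\subset\mathcal H_{k+1}$, \eqref{Bk} gives, for $Q\in\Dcal_k$,
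\begin{equation}\label{defect}
\|(\Pi_{k+1}-\Pi_k)(q\one_Q)\|^2=\langle\Delta_Qq,q\rangle,\qquad\text{where }\Delta_Q:=\int_Q(B_{k+1}-B_k).
\end{equation}
In particular $\Delta_Q\ge0$, and therefore $\tr(B_Q\Delta_Q)\ge0$. Put
$$\alpha_Q:=\tr\Delta_Q+\int_Q|B_{k+1}-B_k|_{HS}^2 .$$
We have $\int_Q\tr(B_{k+1}^2-B_k^2)=\int_Q|B_{k+1}-B_k|^2_{HS}+2\tr(B_Q\Delta_Q)$. Consequently,
$$
0\le\alpha_Q\le\int_Q\Big(\tr(B_{k+1}+B_{k+1}^2)-\tr(B_k+B_k^2)\Big).
$$
When we sum over the subcubes of a given cube, the right-hand side telescopes. By \eqref{Bbounds},
\begin{equation}\label{packing}
\sum_{Q'\subset Q}\alpha_{Q'}\le2N|Q| .
\end{equation}

Now define
$$
Z_k:=B_k^{-1}E_kF,\qquad S_kF:=\Pi_kZ_k .
$$
Property $(a)$ is clear and $(b)$ follows from \eqref{Bk}. For $(c)$, write
\begin{align*}
S_{k+1}F-S_kF&=\Pi_{k+1}(Z_{k+1}-Z_k)+(\Pi_{k+1}-\Pi_k)Z_k,\\
B_{k+1}(Z_{k+1}-Z_k)&=(E_{k+1}F-E_kF)-(B_{k+1}-B_k)Z_k .
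\end{align*}
By \eqref{Bk} and \eqref{Bbounds}, $\|\Pi_{k+1}(Z_{k+1}-Z_k)\|\le\kappa\|B_{k+1}(Z_{k+1}-Z_k)\|$ and $|Z_k|\le\kappa^2|E_kF|$. Using also \eqref{defect}, we obtain
$$
\|S_{k+1}F-S_kF\|^2\le3\kappa^2\|E_{k+1}F-E_kF\|^2+3\kappa^6\sum_{Q\in\Dcal_k}\alpha_Q|F_Q|^2 .
$$
Summing in $k$ and applying \eqref{carleson} and \eqref{packing} gives $(c)$.\qed

\subsection{Proof of Theorem \ref{thm:square}}
Take the grid with base $b=\lceil16n\kappa^{1/2}\rceil$ and an arbitrary origin $y$. Let $F=\nabla f$ and $D_i=S_{i+1}F-S_iF$. By Proposition \ref{prop:martingale}$(b)$,
\begin{equation}\label{cancel}
E_i(F-S_iF)=0\qquad\text{and}\qquad E_iD_i=0 .
\end{equation}
Fix $Q\in\Dcal_k$ and $t\in I_k:=(b^{-k-2},b^{-k-1}]$. On $Q$ we have $S_kF=\nabla h$ with $h$ $L$-harmonic, and we may assume that $f-h$ has mean zero. Then $f-h=\Ncal_Q(F-S_kF)=\phi+\psi$, where
$$
\phi:=\Ncal_Q(F-S_{k+2}F),\qquad\psi:=\Ncal_Q(D_k+D_{k+1}).
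$$
For $l>k+2$, \eqref{cancel} and Lemma \ref{lem:neumann} give
$$
\|\phi\|_Q\le\sum_{i=k+2}^{l-1}b^{-i}\|D_i\|_Q+b^{-l}\|F-S_lF\|_Q .
$$
The last term tends to $0$ as $l\to\infty$, since $\|S_l\|\le\kappa^2$. Therefore
$$
t^{-1}\|\phi\|_Q+\|\nabla\psi\|_Q\le4\sum_{i\ge k}2^{k-i}\|D_i\|_Q .
$$
As $\ell(Q)\ge bt$, Lemma \ref{lem:cacc} applies. Let $U_k(y)=\bigcup_{Q\in\Dcal_k}Q^\circ$. Using the Cauchy--Schwarz inequality and summing over $Q\in\Dcal_k$, we get
$$
\int_{\R^n}\Big(\one_{U_k(y)}-\frac18\Big)|\Qcal_tf|^2\,dx\le C\kappa\sum_{i\ge k}2^{k-i}\|D_i\|^2,\qquad t\in I_k .
$$
We integrate over $I_k$, sum over $|k|\le J$, and use Proposition \ref{prop:martingale}$(c)$:
$$
\sum_{|k|\le J}\int_{I_k}\int_{\R^n}\Big(\one_{U_k(y)}(x)-\frac18\Big)|\Qcal_tf(x)|^2\,dx\,\frac{dt}t\le C\kappa^7N\log b\,\|\nabla f\|^2 .
$$
In this inequality only the sets $U_k(y)=y+U_k(0)$ depend on $y$. They are $b^{-k}\Z^n$-periodic and have density at least $1/2$. So, for each $x$ and each $|k|\le J$, the mean of $\one_{U_k(y)}(x)$ over $y\in[0,b^J)^n$ is at least $1/2$. Averaging in $y$ and letting $J\to\infty$ yields
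$$
\frac38\,\Gcal_L(f)^2\le C\kappa^7N\log b\,\|\nabla f\|^2 .
$$
Since $\log b\le C\kappa\log(2n)$, the proof is complete.\qed

\section{The norm of the Riesz transform}\label{sec:riesz}

\subsection{Proof of Theorem \ref{thm:dim}, part $(a)$}
Suppose that $\Re A\ge\lambda$ and $|A|\le\Lambda$, with $\lambda\le1\le\Lambda$. We apply Theorem \ref{thm:square} to $A/\Lambda$, and then Lemma \ref{lem:abstract}. This gives $W^{1,2}\subset D(L^{1/2})$ and
$$
\|L^{1/2}f\|\le C\Gcal_L(f)\le R(\Lambda/\lambda)^{9/2}\|\nabla f\|,\qquad R:=C\big(N\log(2n)\big)^{1/2}\ge1 .
$$
If $A$ is Hermitian, then $\|L^{1/2}f\|^2=\int\langle A\nabla f,\nabla f\rangle\le\Lambda\|\nabla f\|^2$.

Fix $f\in W^{1,2}$ and $g\in L^2$ with $\|\nabla f\|=\|g\|=1$, and set $\Phi(A)=\int\langle L^{1/2}f,g\rangle$. Along a holomorphic family $A_z$ the resolvents $(I+t^2L_z)^{-1}$ are holomorphic, and hence so are the truncated integrals in \eqref{calderon}. These are bounded locally uniformly in $z$, by Lemma \ref{lem:abstract} and the estimate above. By Vitali's theorem $\Phi(A_z)$ is holomorphic. Theorem \ref{thm:interp} with $\sigma=9/2$ now shows that, for $A\in\Ecal(\kappa,\omega)$,
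$$
\|L^{1/2}f\|\le K_0\|\nabla f\|,\qquad K_0:=C\kappa^9N^\gamma\big(\log(eN)\big)^{10\gamma}.
$$
The same holds for $L^*$. Hence, for $f\in D(L)$,
$$
\kappa^{-1}\|\nabla f\|^2\le\Big|\int\langle L^{1/2}f,(L^*)^{1/2}f\rangle\Big|\le K_0\|L^{1/2}f\|\,\|\nabla f\| .
$$
Since $D(L)$ is a core for $L^{1/2}$, we conclude that $D(L^{1/2})=W^{1,2}$ and that \eqref{kato} holds with $K=\kappa K_0$.\qed

\subsection{Proof of Theorem \ref{thm:dim}, part $(b)$}\label{sub:lower}
For $\omega=0$ take $A=I$. Otherwise we may assume that $\kappa=1/\cos\omega$, because $\Ecal(\kappa,\omega)$ increases with $\kappa$. Let $M$ and $p^k$ be given by Lemma \ref{lem:matrix}. Enumerate the standard basis of $\CC^m\otimes\CC^n$ as $e_j=\mathbf e_{\alpha(j)}\otimes\mathbf e_{i(j)}$, $0\le j<N$. Let $s(\tau)=\dist(\tau,\Z)$, so that $r:=s'$ takes the values $\pm1$. For an integer $J\ge N$, put
$$
\nu_j=2^{J-j},\qquad r_j(x)=r(\nu_jx_{i(j)}),\qquad\Sigma(x)=\operatorname{diag}\big(r_0(x),\dots,r_{N-1}(x)\big),
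$$
and
$$A(x):=\Sigma(x)M\Sigma(x).$$
Then $A$ is real and belongs to $\Ecal(\kappa,\omega)$. The functions
$$
u^k(x):=\sum_{j\le k}p^k_j\,\nu_j^{-1}s(\nu_jx_{i(j)})\,\mathbf e_{\alpha(j)}
$$
satisfy
\begin{equation}\label{uk}
|u^k|\le\frac\kappa{\nu_k},\qquad\nabla u^k=\Sigma p^k,\qquad A\nabla u^k=\sum_{j\ge k}(Mp^k)_j\,r_je_j .
\end{equation}
So $u^k$ is built from waves of period at most $1/\nu_k$, while its flux is built from waves of period at least $1/\nu_k$. We show that this confines its square function to $t\approx1/\nu_k$.

Let $\chi(x)=\prod_{i=1}^n\sqrt2\sin(\pi x_i)\one_{[0,1]}(x_i)$, so that $\|\chi\|=1$ and $\|\partial_i\chi\|=\pi$. We claim that
\begin{equation}\label{wave}
\|\Theta_t(\chi r_je_j)\|\le C(\kappa t\nu_j)^{1/2},\qquad t>0 .
\end{equation}
Put $\delta=t\nu_j$. If $\delta\ge1/4$, the claim follows from \eqref{basic}. If not, let $\widetilde r$ be the continuous function obtained from $r$ by affine interpolation on the $\delta$-neighbourhood of $\frac12\Z$, and let $\widetilde r_j(x)=\widetilde r(\nu_jx_{i(j)})$. The set where $\widetilde r_j\ne r_j$ has measure at most $8\delta$ with respect to $\chi^2dx$. Since $t\le\delta$,
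$$
\|\chi(r_j-\widetilde r_j)\|\le C\delta^{1/2},\qquad t\|\Div(\chi\widetilde r_je_j)\|\le\pi t+Ct\nu_j\delta^{-1/2}\le C\delta^{1/2}.
$$
Now \eqref{wave} follows from the last two inequalities in \eqref{basic}.

Set $f^k=\chi u^k$. Then $A\nabla f^k=\chi A\nabla u^k+G^k$, where $\|G^k\|\le\pi\kappa n^{1/2}/\nu_k$. For $t\nu_k\le1$ we use \eqref{uk}, \eqref{wave}, and $|Mp^k|\le\kappa$. For $t\nu_k>1$ we use $\|\Qcal_tf^k\|\le2\|f^k\|/t$. Altogether,
$$
\|\Qcal_tf^k\|\le C\kappa^{3/2}\vartheta_k(t)+\|\Theta_tG^k\|,\qquad\vartheta_k(t):=\min\{(t\nu_k)^{1/2},(t\nu_k)^{-1}\}.
$$
We have $\sum_k\vartheta_k\le C$ and $\int_0^\infty\vartheta_k\frac{dt}t=3$. Therefore $\int_0^\infty(\sum_k\vartheta_k)^2\frac{dt}t\le CN$.

The terms $G^k$ are negligible. By the Lax--Milgram lemma there is $F^k$ in the $L^2$ closure of $\nabla W^{1,2}$ with $\Div AF^k=\Div G^k$ and $\|F^k\|\le\kappa\|G^k\|$. Then $\Theta_tG^k=\Theta_t(AF^k)$. Theorem \ref{thm:square} and Fatou's lemma give $\int_0^\infty\|\Theta_tG^k\|^2\frac{dt}t\le C_{N,\kappa}\|G^k\|^2$, which tends to $0$ as $J\to\infty$.

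Let $f=\sum_kf^k$. As $J\to\infty$ we also have $\|\nabla f\|\to|\sum_kp^k|$. Hence, for $J$ large, Lemmas \ref{lem:abstract} and \ref{lem:matrix} give
\begin{equation}\label{lower}
\|L^{1/2}f\|\le C\Gcal_L(f)\le C\kappa^{3/2}N^{1/2},\qquad\|\nabla f\|\ge\tfrac12N^{\frac12+\gamma}.
\end{equation}
This is the desired bound.\qed

\subsection{Proof of Theorem \ref{thm:wiener}}
Split $\mathbb N$ into consecutive blocks of lengths $N=1,2,\dots$. Let $A$ be block diagonal. Its $N$-th block is the matrix of Section \ref{sub:lower} with $m=1$ and $n=J=N$, taken as a function of the coordinates in that block. By Lemma \ref{lem:matrix}, $A$ satisfies \eqref{ell} and $|A-I|\le\omega$. The operator $L=\nabla^*A\nabla$ is maximal accretive on $L^2(\mu)$, and \eqref{basic} holds with $\nabla^*$ in place of $\Div$.

We repeat the previous argument in the $N$-th block with $\chi=1$, so that $G^k=0$. Only \eqref{wave} has to be checked. The set where $\widetilde r_j\neq r_j$ has $\mu$-measure at most $C\delta$, because the periodization of the Gaussian density on $\R$ is bounded. Moreover $\nabla^*(\widetilde r_je_j)=-\partial_j\widetilde r_j+x_j\widetilde r_j$, and the second summand has norm at most $1$. So \eqref{wave} holds.

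We obtain $f_N\in\mathbb D^{1,2}\cap D(L^{1/2})$ that satisfies \eqref{lower} and, by \eqref{uk}, $\|f_N\|\le\kappa$. If $D(L^{1/2})$ were contained in $\mathbb D^{1,2}$, the inclusion would be bounded by the closed graph theorem. This contradicts \eqref{lower} as $N\to\infty$.\qed

\section{Weighted estimates for boundary value problems}\label{sec:bvp}

We use the notation of Section \ref{sub:half}. Part $(a)$ of Theorem \ref{thm:bvp} rests on an off-diagonal estimate in the variable $t$.

\begin{proposition}\label{prop:decay}
Let $A\in\Ecal(\kappa,\omega)$ and $0<h\le T$. For either boundary condition,
$$
\big\|\one_{\{t<h\}}\Rcal_A\one_{\{t>T\}}\big\|_{L^2\to L^2}\le C\kappa^3\Big(\frac hT\Big)^{\frac12-\gamma}\Big(\log\frac{eT}h\Big)^{3/2}.
$$
\end{proposition}

\subsection{Proof of Proposition \ref{prop:decay}}
Assume first that $A$ is Hermitian with $\lambda\le A\le\Lambda$. Let $G$ vanish for $t<T$, and put $F=\nabla u=\Rcal_AG$. We claim that
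\begin{equation}\label{slab}
\lambda\|\one_{\{t<h\}}F\|^2\le C\Lambda\frac hT\|F\|^2 .
\end{equation}
We may suppose that $h\le T/2$. Write $\mathfrak e_I(F)=\iint_{I\times\R^n}\langle AF,F\rangle$. If $F'\in V_0$ agrees with $F$ for $t>T$, then $\iint\langle AF,F'-F\rangle=0$ by \eqref{weak}. As $A$ is Hermitian, this means that
\begin{equation}\label{pyth}
\mathfrak e_{(0,T)}(F')-\mathfrak e_{(0,T)}(F)=\mathfrak e_{(0,T)}(F'-F)\ge0 .
\end{equation}
We take for $F'$ the gradient of $u(\rho(t),x)$, where $\rho$ is non-decreasing and $\rho(t)=t$ for $t\ge T$. In the Dirichlet case, $\rho=0$ on $[0,h]$ and $\rho$ maps $[h,T]$ affinely onto $[0,T]$. In the Neumann case, $\rho$ maps $[0,T]$ affinely onto $[h,T]$. Composition with $\rho$ is bounded for the norm $\|\nabla\cdot\|$, and it sends $\mathscr D$ to Lipschitz functions with the same type of support. So it is well defined on $V_0$, and $F'\in V_0$.

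In both cases the slope of the affine piece differs from $1$ by at most $2h/T$ and lies in $[\frac12,2]$. Since $A$ does not depend on $t$, a change of variables gives
$$
\big|\mathfrak e_{(0,T)}(F')-\mathfrak e_{(\rho(0),T)}(F)\big|\le C\Lambda\frac hT\|F\|^2 .
$$
In the Dirichlet case $\rho(0)=0$ and $F'=0$ for $t<h$. Thus $\mathfrak e_{(0,h)}(F)\le\mathfrak e_{(0,T)}(F'-F)$, and \eqref{slab} follows from the identity in \eqref{pyth}. In the Neumann case $\rho(0)=h$, and \eqref{slab} follows from the inequality in \eqref{pyth}.

Now fix unit vectors $G,H\in L^2$, supported in $\{t\ge T\}$ and $\{t\le h\}$ respectively. Set
$$R=(T/h)^{1/2},\qquad\Phi(A)=cR\iint\langle\Rcal_AG,H\rangle .$$
By \eqref{slab} and the bound $\|\Rcal_A\|\le1/\lambda$, the hypotheses of Theorem \ref{thm:interp} hold with $\sigma=3/2$ if $c$ is small enough. That theorem gives the result.\qed

\subsection{Proof of Theorem \ref{thm:bvp}, part $(a)$}
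Let $\one_j$ be the indicator function of $\{2^j<t<2^{j+1}\}$. We apply Proposition \ref{prop:decay} to $A$ if $j<k$ and to $A^*$ if $j>k$, and we use $\|\Rcal_A\|\le\kappa$ if $j=k$. This yields
$$
2^{\frac a2(j-k)}\|\one_j\Rcal_A\one_k\|_{L^2\to L^2}\le C\kappa^3(1+|j-k|)^{3/2}\,2^{-\frac12(1-2\gamma-|a|)|j-k|}.
$$
By Young's inequality on $\ell^2(\Z)$, the energy solution satisfies \eqref{weighted} whenever $G\in L^2\cap L^2(t^a)$.

We next check that $V_0\cap L^2(t^a)\subset V_a$. If $G\in C_c^\infty(\R^{n+1}_+)$, then $PG=\nabla v$, where $v$ is obtained by odd or even reflection and convolution with the fundamental solution of the Laplacian. This function is smooth up to the boundary, and it vanishes there in the Dirichlet case. At infinity, $v=O(|(t,x)|^{-n})$ and $\nabla v=O(|(t,x)|^{-n-1})$. Since $|a|<1$, cutting off at infinity, and near $t=0$ in the Dirichlet case, shows that $PG\in V_a$. The projection $P=\Rcal_I$ is bounded for the norm of $L^2(t^a)$ by the first step. By density, $F=PF\in V_a$ for every $F\in V_0\cap L^2(t^a)$.

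Hence $\Rcal_A$ extends to a bounded operator from $L^2(t^a)$ to $V_a$, and this extension solves \eqref{weak}. The same is true for $A^*$ and $-a$.

For uniqueness, let $F\in V_a$ solve \eqref{weak} with zero right-hand side. Given $G\in L^2(t^{-a})$, let $H\in V_{-a}$ be a solution for $A^*$ with right-hand side $G$. By density each of $F,H$ can be used as a test field in the equation of the other. So $\iint\langle F,G\rangle=\iint\langle AF,H\rangle=0$, and $F=0$.

The statement about boundary data follows as explained in Section \ref{sub:half}, since $|1-2s|<1-2\gamma$ means $\gamma<s<1-\gamma$.\qed

\subsection{Proof of Theorem \ref{thm:bvp}, part $(b)$}
It suffices to treat $m=1$, since we can take diagonal systems. As $\Rcal_A^*=\Rcal_{A^*}$, we may also assume that $a<0$. We have $-a>1-2\gamma$, so we can choose $\alpha\in(\pi/2,\pi)$ such that
$$
\beta:=\frac{\pi/2-\omega}\alpha\qquad\text{satisfies}\qquad2\beta+a<0 .
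$$
In the plane write $(y_0,y_1)=(r\cos\theta,r\sin\theta)$. On the sector $\{|\theta|<\alpha\}$ consider
$$
\widetilde A=\begin{pmatrix}1&-k\sgn y_1\\k\sgn y_1&1\end{pmatrix},\qquad k=\pm\tan\omega .
$$
This matrix satisfies the angle condition in \eqref{ell}. On each side of the ray $\theta=0$ the equation $\Div\widetilde A\nabla u=0$ is Laplace's equation. The angular component of $\widetilde A\nabla u$ is $\mathfrak f=r^{-1}\partial_\theta u+k\sgn(\theta)\,\partial_ru$. For the Dirichlet and Neumann conditions we take, respectively,
\begin{align*}
k&=\tan\omega,&u&=r^\beta\cos(\beta|\theta|+\omega),&\mathfrak f&=-\frac{\beta r^{\beta-1}}{\cos\omega}\sin(\beta\theta);\\
k&=-\tan\omega,&u&=r^\beta\sin(\beta\theta),&\mathfrak f&=\frac{\beta r^{\beta-1}}{\cos\omega}\cos(\beta|\theta|+\omega).
\end{align*}
In both cases $u$ and $\mathfrak f$ are continuous across $\theta=0$. Since $\beta\alpha+\omega=\pi/2$, on the rays $|\theta|=\alpha$ we have $u=0$ in the first case and $\mathfrak f=0$ in the second. As $\beta>0$, $u$ has locally finite energy and the vertex contributes nothing when we integrate by parts. Thus $u$ is a weak solution with the required homogeneous boundary condition.

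The map $(t,x_1)=(y_0-|y_1|\cot\alpha,\,y_1)$ sends the sector onto the half-plane. Its Jacobian matrix $\mathsf J$ has determinant $1$ and depends only on $\sgn x_1$. The new coefficients $A=\mathsf J\widetilde A\mathsf J^{T}$ are real, independent of $t$, and of angle $\omega$. We extend them by the identity matrix in the variables $x'=(x_2,\dots,x_n)$ and multiply by a positive constant, so that $A\in\Ecal(\kappa,\omega)$ for some $\kappa$. In the new variables $u=u(t,x_1)$ is homogeneous of degree $\beta$ and satisfies $\iint A\nabla u\cdot\nabla\varphi=0$ for all $\varphi\in\mathscr D$.

Let $\chi=\chi_1(t,x_1)\chi_2(x')$ be smooth, compactly supported, and equal to $1$ near the origin. Then $\nabla(\chi u)\in V_0$ and
$$
\iint A\nabla(\chi u)\cdot\nabla\varphi=\iint uA\nabla\chi\cdot\nabla\varphi-\iint g\varphi,\qquad\varphi\in\mathscr D,
$$
where $g=\chi_2\,A\nabla u\cdot\nabla\chi_1$ is bounded and has bounded support.

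There is a bounded field $G'$ with bounded support such that $\iint g\varphi=\iint G'\cdot\nabla\varphi$ for all $\varphi\in\mathscr D$. In the Dirichlet case, take $\int_t^\infty g(\tau,x)\,d\tau$ as its $t$-component and let the others vanish. In the Neumann case, testing the planar equation with $\chi_1$ shows that $\iint g\,dt\,dx_1=0$. Put $g_0(t,x)=\one_{(0,1)}(t)\int_0^\infty g(\tau,x)\,d\tau$, and take
$$
\int_t^\infty(g-g_0)(\tau,x)\,d\tau\qquad\text{and}\qquad\int_{x_1}^\infty g_0(t,\xi,x')\,d\xi
$$
as the $t$- and $x_1$-components of $G'$.

Therefore $\nabla(\chi u)=\Rcal_AG$ with $G=uA\nabla\chi-G'$. This field is bounded and has bounded support, so it lies in $L^2\cap L^2(t^a)$ because $a>-1$. On the other hand, $|\nabla u|^2t^a$ is homogeneous of degree $2\beta-2+a<-2$ in $(t,x_1)$. It is not integrable near the origin, and so $\Rcal_AG\notin L^2(t^a)$.\qed

\end{document}
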